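\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fJ}{{\mathfrak J}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\essinf}{ess\,inf}
\DeclareMathOperator{\esssup}{ess\,sup}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{Theorem}{Theorem}
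\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title[The Hartman--Wintner theorem on the sphere]{The Hartman--Wintner
theorem on the sphere and on Siegel domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Toeplitz operator, Hardy space, essential spectrum, Siegel
domain, Heisenberg group, Paley--Wiener theorem, Fredholm index.}
\thanks{{\em Math Subject Classification} 47B35, 32A35, 32M15, 43A80.}

\begin{abstract}
We study the spectra of Toeplitz operators with bounded measurable
symbols on Hardy spaces in several complex variables. We prove that for
a real symbol the spectrum is the whole interval between the essential
infimum and the essential supremum. This holds on the unit sphere, on
the boundary of every smooth bounded strongly pseudoconvex domain of
dimension at least two, and on the \v Silov boundary of every bounded
symmetric domain. For a complex symbol, the essential range lies in a
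single component of the essential spectrum.

Using the Paley--Wiener decomposition of the Hardy space into Fock
spaces, we also show that on the sphere the essential spectrum can have
infinitely many components. This disproves a conjecture of Davie and
Jewell. Moreover, every integer is the index of a Fredholm Toeplitz
operator on the sphere with scalar symbol.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

Let $\bbT$ be the unit circle and let $P$ be the orthogonal projection
of $L^2(\bbT)$ onto the Hardy space $H^2(\bbT)$. The Toeplitz operator
with symbol $\ph\in L^\infty(\bbT)$ is given by $T_\ph f=P(\ph f)$, for
$f\in H^2(\bbT)$. By a classical theorem of Hartman and Wintner
\cite{HW}, if $\ph$ is real, then
\begin{equation}\label{HW-eq}
\sigma(T_\ph)=[\essinf\ph,\ \esssup\ph]\,.
\end{equation}
For complex $\ph$, the spectrum $\sigma(T_\ph)$ and the essential
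spectrum $\sigma_e(T_\ph)$ both contain the essential range $R(\ph)$,
and both are connected. Connectedness is due to Widom \cite{Wid} for
the former and to Douglas for the latter, see \cite[Chapter 7]{Dou}.
The proofs use the fact that the orthogonal complement of $H^2(\bbT)$
consists of conjugates of holomorphic functions, which fails in several
variables.

Let $S$ be the unit sphere of $\bbC^{n+1}$, $n\ge1$. Davie and Jewell
\cite{DJ} examined how much of this theory survives on $H^2(S)$. They
proved that $R(\ph)\subseteq\sigma(T_\ph)$ and that Widom's theorem
fails. Two questions remained after their work.
\begin{itemize}
\item[(Q1)] Does \eqref{HW-eq} hold for every real $\ph\in L^\infty(S)$?
\item[(Q2)] Is $\sigma_e(T_\ph)$ connected for every $\ph\in L^\infty(S)$?
\end{itemize}
The positive answer to (Q2) is known as the Davie--Jewell conjecture.
For continuous symbols both answers are positive, because
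$\sigma_e(T_\ph)=\ph(S)$ by a theorem of Coburn \cite{Cob}. As far as we
know, neither question has been answered for general symbols, and (Q1)
was open even for characteristic functions of measurable sets. On the
Bergman space of the disc the essential spectrum can be disconnected,
even for harmonic symbols \cite{SZ}.

We show that the answer to (Q1) is positive and the answer to (Q2) is
negative. The positive results hold in the following setting.

\begin{definition}
By an {\em admissible boundary} $X$ we mean either
\begin{itemize}
\item[(A)] the boundary of a bounded strongly pseudoconvex domain of
class $C^\infty$ in $\bbC^{n+1}$, $n\ge1$, with its surface measure; or
\item[(B)] the \v Silov boundary of a bounded symmetric domain in its
circled realization, with the probability measure invariant under the
linear automorphisms.
\end{itemize}
We denote by $H^2(X)\subseteq L^2(X)$ the space of boundary values of
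the Hardy space of the domain, and by $P$ the Szeg\H o projection onto
$H^2(X)$. For $\ph\in L^\infty(X)$ and $f\in H^2(X)$ we set
$T_\ph f=P(\ph f)$.
\end{definition}

The sphere belongs to both classes. Our starting point is the approach
of Arcozzi, Monguzzi, Peloso and Salvatori \cite{AMPS}. They replace
the ball by the Siegel upper half-space
$$
\cU=\big\{(\zeta',\zeta_{n+1})\in\bbC^n\times\bbC:\
\Im\zeta_{n+1}>\tfrac14|\zeta'|^2\big\}\,,
$$
whose boundary is the Heisenberg group $\bbH_n$. The Fourier transform
then turns Hilbert spaces of holomorphic functions into direct integrals
of Fock spaces, where they compute norms and reproducing kernels fibre
by fibre. We do the same with Toeplitz operators, and we need the
decomposition on general Siegel domains.

Let $\Omega\subset\bbR^m$ be a non-empty open convex cone that contains
no line, and let
$\Omega^*=\{\lambda:\lambda\cdot y>0\text{ for all }
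y\in\overline\Omega\setminus\{0\}\}$. Let
$\Phi:\bbC^n\times\bbC^n\to\bbC^m$, $n\ge0$, be a hermitian map such
that $\Phi(z,z)\in\overline\Omega\setminus\{0\}$ for $z\ne0$. The
associated Siegel domain is
$$
\big\{(z,\zeta)\in\bbC^n\times\bbC^m:\ \Im\zeta-\Phi(z,z)\in\Omega\big\}\,.
$$
Its \v Silov boundary consists of the points $[z,t]:=(z,t+i\Phi(z,z))$,
$t\in\bbR^m$. We identify it with the group $\cN=\bbC^n\times\bbR^m$,
with Lebesgue measure and product
$$
[z,t][w,s]=[z+w,\ t+s+2\Im\Phi(z,w)]\,.
$$
We define $H^2(\cN)$, $P$ and $T_\ph$ as before. The choice $m=1$,
$\Phi(z,w)=\frac14z\cdot\bar w$ gives $\cU$ and $\bbH_n$. For
$f\in L^2(\cN)$ we write
$$
\widehat f(z,\lambda)=(2\pi)^{-m/2}\int_{\bbR^m}f[z,t]\,
e^{-i\lambda\cdot t}\,dt\,.
$$
The following Paley--Wiener theorem is the one that \cite{AMPS} extends,
in the case of $\cU$, to a scale of spaces. We state it in terms of the
Fourier transform in the central variable.

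\begin{Theorem}[\cite{KS,OV}]
A function $f\in L^2(\cN)$ belongs to $H^2(\cN)$ if and only if
\begin{itemize}
\item[(i)] $\widehat f(\cdot,\lambda)=0$ for almost every
$\lambda\notin\Omega^*$;
\item[(ii)] $z\mapsto e^{\lambda\cdot\Phi(z,z)}\widehat f(z,\lambda)$ is
entire for almost every $\lambda\in\Omega^*$.
\end{itemize}
\end{Theorem}

We begin with the answer to (Q1).

\begin{theorem}\label{main-1}
Let $X$ be an admissible boundary and let $\ph\in L^\infty(X)$ be real.
Then
$$
\sigma(T_\ph)=\sigma_e(T_\ph)=[\essinf\ph,\ \esssup\ph]\,.
$$
\end{theorem}

This follows from the next result, which is the part of the theorems of
Widom and Douglas that remains true in several variables.

\begin{theorem}\label{main-2}
Let $X$ be an admissible boundary and let $\ph\in L^\infty(X)$. Then
$R(\ph)$ is contained in a single connected component of
$\sigma_e(T_\ph)$.
\end{theorem}

Other components do occur, and this answers (Q2).

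\begin{theorem}\label{main-3}
Let $n\ge1$ and $\tau>0$. For $\omega=(\omega',\omega_{n+1})\in S$ with
$\omega'\ne0$, set
$$
\ph_\tau(\omega)=\Big(\frac{2|\omega'|^2}{|1-\omega_{n+1}|^2}\Big)^{i\tau}\,.
$$
Then
$$
\sigma_e(T_{\ph_\tau})=\sigma(T_{\ph_\tau})
=\bbT\cup\bigcup_{k\ge0}r_k\bbT\,,\qquad
r_k=\frac{|\Gamma(k+n+i\tau)|}{\Gamma(k+n)}\,.
$$
The radii $r_k$ increase strictly to $1$. In particular,
$\sigma_e(T_{\ph_\tau})$ has infinitely many components.
\end{theorem}

When $n\ge1$, a Fredholm Toeplitz operator on $H^2(S)$ with continuous
scalar symbol has index zero \cite{Cob}. In Theorem \ref{index-thm} we
use $\ph_\tau$ to obtain bounded scalar symbols of any index.

The proof of Theorem \ref{main-2} has two steps. In case (A) we attach
an index to each open and closed subset $Z$ of $\sigma_e(T_\ph)$. Using
the dilations of $\bbH_n$, we compute this index at an arbitrary
Lebesgue point $x$ of $\ph$, and we find that it records whether
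$\ph(x)\in Z$. In higher rank the commutators of $P$ with continuous
functions are not compact, and this index is not defined. There we use
the Paley--Wiener theorem and send the frequency $\lambda$ to infinity
along the boundary of $\Omega^*$. In the limit we obtain Toeplitz
operators on Heisenberg subgroups of $\cN$, to which the first step
applies.

Several ingredients have precedents. The index that we use is the
pairing of Paschke duality \cite{Pas}. The principle that a non-zero
index closes spectral gaps comes from the theory of the quantum Hall
effect, see for instance \cite{LT}, where the region considered is a
half-plane. The point here is that a Lebesgue point suffices to localize
the index, so that the symbol needs no regularity. For tube domains, the
passage from a cone to its supporting half-spaces is classical, see
\cite{DH}. Fibrewise diagonalization of Toeplitz operators on the
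Bergman spaces of $\cU$ appears in \cite{QV}, and oscillating radial
symbols on the disc are studied in \cite{GV}.

Section \ref{prel-sec} collects the known facts that we use. Sections
\ref{spc-sec} and \ref{Siegel-sec} treat strongly pseudoconvex domains
and Siegel domains, and contain the proofs of Theorems \ref{main-1} and
\ref{main-2}. Theorem \ref{main-3} is proved in Section
\ref{sphere-sec}. Section \ref{final-sec} deals with the Fredholm index
and lists some open questions.

\section{Preliminaries}\label{prel-sec}

We use the same symbol for a function and for the operator of
multiplication by it. The ideal of compact operators is denoted by
$\cK$. If $A_j$ is a bounded family such that $A_j$ and $A_j^*$ tend to
$0$ strongly, and $K\in\cK$, then $\|A_jK\|+\|KA_j\|\to0$. We use this
fact without further comment.

The components of a compact set are intersections of relatively open and
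closed subsets. Hence the conclusion of Theorem \ref{main-2} follows
from the following property:
\begin{equation}\label{star}
\parbox{0.82\textwidth}{$\ph\in\sigma_e(T_\ph)$ a.e., and
$\one_Z\circ\ph$ is a.e.\ constant for every relatively open and closed
$Z\subseteq\sigma_e(T_\ph)$.}
\end{equation}

\subsection{The Szeg\H o projection of a Siegel domain}\label{Fock-subsec}

For a positive definite hermitian form $H$ on $\bbC^n$, let
$$
\cF_H=\big\{g\in L^2(\bbC^n):\ e^{H(z,z)}g(z)\text{ is entire}\big\}
$$
be the corresponding Fock space, and let $\Pi_H$ be the orthogonal
projection onto it. The Paley--Wiener theorem says that
\begin{equation}\label{P-fibre}
\widehat{Pf}(\cdot,\lambda)=\one_{\Omega^*}(\lambda)\,
\Pi_{\lambda\cdot\Phi}\widehat f(\cdot,\lambda)\,.
\end{equation}
If $A\in GL(n,\bbC)$, the unitary map $g\mapsto|\det A|\,g\circ A$ sends
$\cF_H$ onto $\cF_{H(A\cdot,A\cdot)}$. This map is strongly continuous
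in $A$, so that $\Pi_H$ is strongly continuous in $H$. We also have
$\Pi_{H'\oplus H''}=\Pi_{H'}\otimes\Pi_{H''}$. The left translations of
$\cN$ extend to affine automorphisms of the domain, and they commute
with $P$.

\subsection{The Cayley transform}\label{Cayley-subsec}

The map
$$
\cC(\omega)=\Big(\frac{2\omega'}{1-\omega_{n+1}},\
i\,\frac{1+\omega_{n+1}}{1-\omega_{n+1}}\Big)
$$
sends the unit ball onto $\cU$. For a suitable constant $c$, the operator
$f\mapsto c(\zeta_{n+1}+i)^{-n-1}f\circ\cC^{-1}$ is unitary from
$L^2(S)$ onto $L^2(\bbH_n)$ and maps $H^2(S)$ onto $H^2(\bbH_n)$.
Therefore $T_\ph$ is unitarily equivalent to $T_{\ph\circ\cC^{-1}}$.

More generally, a Cayley transform maps each bounded symmetric domain
onto a Siegel domain. A weighted composition with this transform is
unitary from $L^2(X)$ onto $L^2(\cN)$ and maps $H^2(X)$ onto $H^2(\cN)$
\cite{Kor}. The Siegel domains that arise in this way have the following
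structure \cite[Chapter V]{Sat}. The space $\bbR^m$ is a Euclidean
Jordan algebra with unit $e$, and $\overline\Omega$ is its cone of
squares. For a suitable hermitian product on $\bbC^n$,
\begin{equation}\label{Jordan}
\lambda\cdot\Phi(z,w)=\langle\pi(\lambda)z,w\rangle\,,
\end{equation}
where $\pi$ is a unital Jordan homomorphism into the self-adjoint
operators on $\bbC^n$.

\subsection{Strongly pseudoconvex boundaries}\label{spc-subsec}

Let $X$ be as in (A), with a smooth defining function $\rho$. Since
$n\ge1$, Hartogs' theorem implies that $X$ is connected. We set $Q=2n+2$
and
$$
d(x,y)=|x-y|+|\partial\rho(x)(x-y)|^{1/2}\,,\qquad x,y\in X\,.
$$
Then $d$ is a quasi-distance, $d(x,y)$ is comparable to $d(y,x)$, and the
ball $B(x,r)$ has measure comparable to $r^Q$ for $0<r\le1$. By
\cite[Chapter I]{Ste}, almost every $x$ is a {\em Lebesgue point} of a
given $\ph\in L^\infty(X)$, that is,
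$$
r^{-Q}\int_{B(x,r)}|\ph-\ph(x)|\to0\qquad\text{as }r\to0\,.
$$

We need two results on $P$. First, away from the support of $f$, $Pf$
is given by integration against a kernel $\mathsf S$ that satisfies
\begin{equation}\label{size}
|\mathsf S(y,y')|\le C\,d(y,y')^{-Q}\,,
\end{equation}
see \cite{BS,PS}. Second, if $u:X\to U(N)$ is smooth, then the Toeplitz
operator $T_u$ on $H^2(X)\otimes\bbC^N$ is Fredholm and
\begin{equation}\label{BdM-eq}
\ind T_u=c_n\int_X\tr\big((u^{-1}du)^{2n+1}\big)\,,\qquad c_n\ne0\,.
\end{equation}
This is the index theorem of Boutet de Monvel \cite{BdM}; for the ball
it goes back to \cite{Ven,Cob}.

We fix $N$ and a smooth map $\beta:\bbH_n\to U(N)$, equal to the identity
matrix outside a compact set, such that
\begin{equation}\label{Bott}
\int_{\bbH_n}\tr\big((\beta^{-1}d\beta)^{2n+1}\big)\ne0\,.
\end{equation}
A representative of the Bott generator of $\pi_{2n+1}(U(N))$, $N\ge n+1$,
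has this property. Operators on scalar functions act on
$\bbC^N$-valued functions componentwise.

\section{The strongly pseudoconvex domains}\label{spc-sec}

In this section $X$ is as in (A). We start with a standard description
of commutators.

\begin{lem}\label{comm-lem}
If $v$ is a smooth function on $X$, then $[P,v]=Pv-vP$ is the integral
operator with kernel $\mathsf S(y,y')\big(v(y')-v(y)\big)$, and it is
compact.
\end{lem}

\begin{proof}
Let $A$ be this integral operator. By \eqref{size}, its kernel is bounded
by $Cd^{1-Q}$. The part of the kernel where $d<\eps$ has norm $O(\eps)$
by Schur's test, and the remaining part is bounded. Hence $A$ is compact.

Set $A'=[P,v]-A$. Then $\langle A'f,g\rangle=0$ when $f$ and $g$ have
disjoint supports. By inner regularity of the measure,
$\one_{X\setminus Y}A'\one_Y=0$ for every measurable $Y$. Thus $A'$
commutes with all multiplication operators, and it is multiplication by
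some $a\in L^\infty(X)$.

Let $B=B(x,r)$. Replacing $v$ by $v-v(x)$, we see that
$|\langle[P,v]\one_B,\one_B\rangle|\le Cr|B|$. The kernel bound gives the
same estimate for $A$. Hence the mean of $a$ on $B$ is $O(r)$, and $a=0$
a.e.
\end{proof}

We now place shrinking copies of $\beta$ on $X$. A {\em frame} at
$x\in X$ is a system of unitary affine coordinates
$\zeta=(\zeta',\zeta_{n+1})$, centred at $x$, in which the inner unit
normal at $x$ is $(0,i)$. In a neighbourhood of $x$ of fixed size, $X$ is
a graph
$$
\Im\zeta_{n+1}=O\big(|\zeta'|^2+|\Re\zeta_{n+1}|^2\big)\,.
$$
For $0<r\le r_0$, with $r_0$ small and independent of the frame, we
define on this neighbourhood
\begin{equation}\label{ur-def}
u_r=\beta\big[r^{-1}\zeta',\ r^{-2}\Re\zeta_{n+1}\big]\,.
\end{equation}
We extend $u_r$ by the identity matrix to a smooth map $X\to U(N)$.

The frames form a bundle over $X$ with fibre $U(n)$, hence a connected
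space. The map $u_r$ depends continuously, in the uniform norm, on $r$
and on the frame. By \eqref{BdM-eq} and \eqref{Bott},
\begin{equation}\label{nonzero}
\ind T_{u_r}\ne0\,.
\end{equation}

\begin{lem}\label{Leb-lem}
Fix a frame at $x$, and let $w_r$ denote either $u_r$ or $u_r^*$. If
$\psi\in L^\infty(X)$ and $r^{-Q}\int_{B(x,r)}|\psi|\to0$ as $r\to0$,
then
$$
\big\|\psi\,[P,w_r]\big\|+\big\|[P,w_r]\,\psi\big\|\to0
\qquad\text{as }r\to0\,.
$$
\end{lem}

\begin{proof}
The form $\partial\rho(x)$ is a non-zero multiple of $d\zeta_{n+1}$. On
the support of $w_r-I$ we have $|\zeta'|\le Cr$ and
$|\zeta_{n+1}|\le Cr^2$. Hence this support lies in $B_r:=B(x,C_0r)$,
for a suitable $C_0$.

Let $y\in B_r$ and $d=d(y,y')\le r$. Then $|\zeta'(y)-\zeta'(y')|\le d$
and
\begin{align*}
|\zeta_{n+1}(y)-\zeta_{n+1}(y')|
&\le C|\partial\rho(x)(y-y')|\\
&\le C\big(|\partial\rho(y)(y-y')|+|x-y|\,|y-y'|\big)\le Crd\,.
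\end{align*}
Therefore $|w_r(y)-w_r(y')|\le C\min(1,d/r)$ for all $y,y'\in X$. By
Lemma \ref{comm-lem}, the kernel of $[P,w_r]$ is bounded by
$$
C\,d^{-Q}\min(1,d/r)\big(\one_{B_r}(y)+\one_{B_r}(y')\big)\,.
$$

Fix $0<\eps<1$ and split this kernel into three parts. The part where
$d<\eps r$ has norm at most $C\eps$, by Schur's test. The part where
$d>r/\eps$ has squared Hilbert--Schmidt norm at most
$Cr^Q(r/\eps)^{-Q}=C\eps^Q$. The remaining part is bounded by
$C(\eps r)^{-Q}$, and it vanishes unless both $y$ and $y'$ lie in
$B(x,Cr/\eps)$. After multiplication by $\psi(y)$ or by $\psi(y')$, its
squared Hilbert--Schmidt norm is at most
$$
C_\eps\,r^{-Q}\int_{B(x,Cr/\eps)}|\psi|^2\,,
$$
which tends to $0$ with $r$. We conclude by letting first $r\to0$ and
then $\eps\to0$.
\end{proof}

Given a frame at $x$, we denote by $\fJ_x$ the set of bounded operators
$A$ on $H^2(X)$ such that, for both $w_r=u_r$ and $w_r=u_r^*$,
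\begin{equation}\label{J-def}
\big\|[A,T_{w_r}]\big\|+\big\|A(T_{w_r}T_{w_r}^*-I)\big\|\to0
\qquad\text{as }r\to0\,.
\end{equation}
This set is a norm closed algebra.

\begin{lem}\label{J-lem}
The following properties hold.
\begin{itemize}
\item[(i)] If $\psi\in L^\infty(X)$ and $w:X\to U(N)$ is smooth, then
$[T_\psi,T_w]$ and $T_wT_w^*-I$ are compact.
\item[(ii)] The algebra $\fJ_x$ contains $\cK$, and it contains $T_\psi$
for every $\psi$ as in Lemma \ref{Leb-lem}.
\end{itemize}
\end{lem}

\begin{proof}
Set $L=[P,w]$. We have $PwP=wP+LP=Pw-PL$ and $PL=L(I-P)$. Hence, on
$H^2(X)\otimes\bbC^N$,
\begin{align*}
[T_\psi,T_w]&=P\psi L+PL\psi\,,\\
T_wT_w^*-I&=-L(I-P)w^*\,,\\
T_\psi(T_wT_w^*-I)&=-P\psi L(I-P)w^*\,.
\end{align*}
Now (i) follows from Lemma \ref{comm-lem}, and the second assertion in
(ii) follows from Lemma \ref{Leb-lem}. Finally, the support of $u_r-I$
shrinks to $x$, so that $T_{u_r}$ and $T_{u_r}^*$ tend strongly to $I$.
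This gives $\cK\subseteq\fJ_x$.
\end{proof}

Fix $\ph\in L^\infty(X)$, and let $\fB$ be the $C^*$-algebra generated by
$I$, $T_\ph$ and $\cK$. By Lemma \ref{J-lem} (i), every element of $\fB$
commutes with $T_{u_r}$ and $T_{u_r}^*$ modulo compact operators.

\begin{prop}\label{index-prop}
Let $E\in\fB$ be such that $E^2-E\in\cK$. Then $I+E(T_{u_r}-I)$ is
Fredholm, and its index $\nu(E)$ depends neither on $r$ nor on the point
and the frame. Moreover,
\begin{itemize}
\item[(i)] $\nu(E)+\nu(I-E)=\nu(I)\ne0$;
\item[(ii)] if $E\in\fJ_x$ for some $x$ and some frame at $x$, then
$\nu(E)=0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $w_r$ be $u_r$ or $u_r^*$, and set $V=T_{w_r}-I$. Since
$V+V^*+VV^*=T_{w_r}T_{w_r}^*-I$, we have
\begin{multline}\label{parametrix}
(I+EV)(I+EV^*)-I\\
=E(T_{w_r}T_{w_r}^*-I)+(E^2-E)VV^*+E[V,E]V^*\,.
\end{multline}
The three terms on the right are compact. Using both choices of $w_r$, we
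see that $F_r=I+E(T_{u_r}-I)$ and $G_r=I+E(T_{u_r}^*-I)$ are inverses of
each other modulo compact operators. Thus $F_r$ is Fredholm. It depends
continuously in norm on $r$ and on the frame, which vary in a connected
space. Hence its index is constant.

With $V=T_{u_r}-I$, the operator $EV(I-E)V$ is compact. Therefore
$(I+EV)(I+(I-E)V)$ is a compact perturbation of $T_{u_r}$, and (i)
follows from \eqref{nonzero}.

Suppose that $E\in\fJ_x$. As $r\to0$, the first and third terms on the
right of \eqref{parametrix} tend to $0$ in norm, by \eqref{J-def}. So
does the second, because $E^2-E$ is compact and $V,V^*\to0$ strongly.
Thus, for small $r$, both $F_rG_r$ and $G_rF_r$ are invertible. Then
$F_r$ is invertible, and $\nu(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2} in case {\rm (A)}]
We verify \eqref{star}. Let $x$ be a Lebesgue point of $\ph$, and choose
a frame at $x$. Let $\fB_x$ be the norm closed algebra generated by
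$\cK$, $T_{\ph-\ph(x)}$ and $T_{\ph-\ph(x)}^*$. Then
$\fB=\bbC I+\fB_x$, and $\fB_x\subseteq\fJ_x$ by Lemma \ref{J-lem} (ii).
Since $\nu(I)\ne0$, Proposition \ref{index-prop} (ii) shows that
$I\notin\fB_x$. Hence $\fB_x$ is the kernel of a character $\chi_x$ of
$\fB$. This character vanishes on $\cK$, and $\chi_x(T_\ph)=\ph(x)$.

The quotient $\fB/\cK$ is a unital $C^*$-subalgebra of the Calkin
algebra. Hence the spectrum of the class of $T_\ph$ in $\fB/\cK$ is
$\sigma_e(T_\ph)$. In particular, $\ph(x)\in\sigma_e(T_\ph)$.

Let $Z\subseteq\sigma_e(T_\ph)$ be relatively open and closed. The
holomorphic functional calculus gives an idempotent $\one_Z(T_\ph+\cK)$
in $\fB/\cK$, which we lift to an operator $E\in\fB$. The operator $E$
does not depend on $x$, and $\chi_x(E)=\one_Z(\ph(x))$.

If $\ph(x)\notin Z$, then $E\in\fB_x$, and $\nu(E)=0$. If $\ph(x)\in Z$,
then $I-E\in\fB_x$, so that $\nu(I-E)=0$ and $\nu(E)=\nu(I)$. In both
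cases,
$$
\one_Z(\ph(x))=\frac{\nu(E)}{\nu(I)}\,.
$$
The right hand side is independent of $x$, and \eqref{star} follows.
\end{proof}

By the Cayley transform we obtain the following consequence. The case
$k=0$, where $\bbH_0=\bbR$, is the one-variable theorem of Douglas.

\begin{cor}\label{Heis-cor}
Let $k\ge0$ and $\psi\in L^\infty(\bbH_k)$. Then $R(\psi)$ is contained
in a single component of $\sigma_e(T_\psi)$.
\end{cor}

\section{The Siegel domains}\label{Siegel-sec}

Let $\Omega$, $\Phi$ and $\cN$ be as in the Introduction. A unit vector
$v\in\overline\Omega$ is {\em exposed} if there exists $\xi\in\bbR^m$
such that
\begin{equation}\label{exposed}
\xi\cdot y\ge0\ \text{ on }\overline\Omega
\qquad\text{and}\qquad
\{y\in\overline\Omega:\ \xi\cdot y=0\}=[0,\infty)\,v\,.
\end{equation}
The exposed vectors span $\bbR^m$, by Straszewicz's theorem
\cite[Section 18]{Roc}. For such a vector we set
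$$
E_v=\{z\in\bbC^n:\ \Phi(z,z)\in[0,\infty)\,v\}\,,\qquad
\cN_v=E_v\times\bbR v\,.
$$
The set $E_v$ is the null space of the positive semidefinite form
$\xi\cdot\Phi$. Hence it is a complex subspace, and
$\xi\cdot\Phi(z,w)=0$ for all $z\in E_v$ and $w\in\bbC^n$. By
polarization, $\Phi(z,w)=h(z,w)v$ for $z,w\in E_v$, where $h$ is a
positive definite hermitian form. Thus $\cN_v$ is a subgroup of $\cN$.

In the coordinates $(z,s)\mapsto[z,sv]$, the group $\cN_v$ is the
boundary of the domain $\{\Im\zeta>h(z,z)\}$. A linear change of
variables identifies it with $\bbH_k$, $k=\dim E_v$. We denote its
Szeg\H o projection by $P_v$.

In the next two lemmas we assume that $m\ge2$, and we fix $v$ and $\xi$
as in \eqref{exposed}. Notice that $\xi\ne0$. We choose a complement
$E''$ of $E_v$ in $\bbC^n$ and write
$$
z=z'+z''\in E_v\oplus E''\,,\qquad t=sv+t'\in\bbR v\oplus v^\perp\,.
$$
Accordingly,
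$L^2(\cN)=L^2(\cN_v)\otimes L^2(v^\perp)\otimes L^2(E'')$. The
restriction $H''$ of $\xi\cdot\Phi$ to $E''$ is positive definite. For
$j\ge1$ we set $A_jz=z'+j^{-1/2}z''$, and we define a unitary operator on
$L^2(\cN)$ by
$$
W_jf[z,t]=|\det A_j|\,e^{-ij\xi\cdot t}f[A_jz,t]\,.
$$

\begin{lem}\label{limit-lem}
As $j\to\infty$, $W_j^*\to0$ weakly, and $W_jPW_j^*$ converges strongly
to $P_\infty=P_v\otimes I\otimes\Pi_{H''}$.
\end{lem}

\begin{proof}
We have $\widehat{W_jf}(z,\mu)=|\det A_j|\,\widehat f(A_jz,\mu+j\xi)$. If
$\widehat f$ and $\widehat g$ have bounded support in the second
variable, then $\langle W_jf,g\rangle=0$ for large $j$. This proves the
first assertion.

By \eqref{P-fibre}, the operator $W_jPW_j^*$ acts on the fibre over $\mu$
as $\one_{\Omega^*}(\mu+j\xi)\,\Pi_{H_{j,\mu}}$, where
$$
H_{j,\mu}(z,w)=(\mu+j\xi)\cdot\Phi(A_jz,A_jw)
=\mu\cdot\Phi(A_jz,A_jw)+H''(z'',w'')\,.
$$
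If $\mu\cdot v\le0$, then $(\mu+j\xi)\cdot v\le0$, and the fibre operator
vanishes for all $j$.

Suppose that $\mu\cdot v>0$. Then $\mu\cdot y>0$ for the unit vectors
$y\in\overline\Omega$ near $v$, while $\xi\cdot y$ has a positive lower
bound on the other unit vectors of $\overline\Omega$. Hence
$\mu+j\xi\in\Omega^*$ for large $j$. Moreover, $H_{j,\mu}$ converges to
the positive definite form $(\mu\cdot v)h\oplus H''$. By Subsection
\ref{Fock-subsec}, the fibre operator converges strongly to
$\Pi_{(\mu\cdot v)h}\otimes\Pi_{H''}$.

The variable dual to $s$ is $\mu\cdot v$. By \eqref{P-fibre} for
$\cN_v$, the limits just found are the fibres of $P_\infty$. Dominated
convergence completes the proof.
\end{proof}

Let $\ph$ be a bounded Borel function on $\cN$. For $x\in\cN$ we define a
function on $\cN_v$ by $\ph_x(y)=\ph(xy)$, and we let $T^v_{\ph_x}$ be
the corresponding Toeplitz operator on $H^2(\cN_v)$.

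\begin{lem}\label{leaf-lem}
For almost every $x\in\cN$ we have
$\sigma(T^v_{\ph_x})\subseteq\sigma_e(T_\ph)$.
\end{lem}

\begin{proof}
Right translations act continuously on $L^1_{\rm loc}(\cN)$. Hence, by
dominated convergence,
\begin{equation}\label{symbol-limit}
\ph\big(x[A_jz,t]\big)\to\ph\big(x[z',t]\big)
\end{equation}
in $L^1_{\rm loc}(\cN\times\cN)$, as functions of $x$ and $[z,t]$. We
pass to a subsequence along which the convergence holds a.e. Then, for
almost every $x$, \eqref{symbol-limit} holds for almost every $[z,t]$.
We call such points $x$ good.

Let $\alpha\notin\sigma_e(T_\ph)$, and let $\psi$ denote either
$\ph-\alpha$ or its complex conjugate. There exist $c=c(\alpha)>0$ and a
finite rank operator $K$ such that, for both choices of $\psi$,
$$
\|P\psi Pf\|+\|Kf\|\ge c\,\|Pf\|\,,\qquad f\in L^2(\cN)\,.
$$
Left translations commute with $P$. Hence the same inequality holds with
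$\psi(x\,\cdot)$ in place of $\psi$, with the same $c$ and with another
finite rank operator $K_x$.

Let $x$ be good, and apply this inequality to $W_j^*f$. By Lemma
\ref{limit-lem}, $K_xW_j^*f\to0$. The operator
$W_j\,\psi(x\,\cdot)\,W_j^*$ is multiplication by $\psi(x[A_jz,t])$. It
converges strongly to multiplication by $\psi_\infty[z,t]=\psi(x[z',t])$.
Using Lemma \ref{limit-lem} again, we obtain
$$
\|P_\infty\psi_\infty P_\infty f\|\ge c\,\|P_\infty f\|\,.
$$
We take $f=g\otimes a\otimes g''$, with $g\in H^2(\cN_v)$,
$a\in L^2(v^\perp)$ and $0\ne g''\in\cF_{H''}$. Since
$[z',sv+t']=[0,t'][z',sv]$, the inequality becomes
$$
\int_{v^\perp}|a(t')|^2
\Big(\big\|T^v_{\psi_{x[0,t']}}g\big\|^2-c^2\|g\|^2\Big)\,dt'\ge0\,.
$$
Here $a$ is arbitrary, and we may let $g$ run through a countable dense
set. Hence $T^v_{\psi_{x[0,t']}}$ is bounded below by $c$ for almost
every $t'$. By Fubini's theorem and the translation invariance of the
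measure, $T^v_{\psi_x}$ is bounded below by $c$ for almost every $x$.

This holds for both choices of $\psi$. Thus, for almost every $x$, the
operator $T^v_{\ph_x}-\alpha$ has an inverse of norm at most
$1/c(\alpha)$. Then $\sigma(T^v_{\ph_x})$ misses the open disc of centre
$\alpha$ and radius $c(\alpha)$. Countably many of these discs cover
$\bbC\setminus\sigma_e(T_\ph)$, and the lemma follows.
\end{proof}

\begin{thm}\label{Siegel-thm}
Suppose that the subspaces $E_v$, with $v$ exposed, span $\bbC^n$. Then,
for every $\ph\in L^\infty(\cN)$, the set $R(\ph)$ is contained in a
single component of $\sigma_e(T_\ph)$.
\end{thm}

\begin{proof}
For $m=1$ this is Corollary \ref{Heis-cor}. Let $m\ge2$. We choose a
bounded Borel representative of $\ph$ and verify \eqref{star}.

Let $v$ be exposed. By Corollary \ref{Heis-cor} and Lemma
\ref{leaf-lem}, for almost every $x$ the essential range of $\ph_x$ lies
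in a connected subset of $\sigma_e(T_\ph)$. In particular,
$\ph(xy)\in\sigma_e(T_\ph)$ for almost every
$(x,y)\in\cN\times\cN_v$. Fixing a suitable $y$, we see that
$\ph\in\sigma_e(T_\ph)$ a.e.

Let $Z\subseteq\sigma_e(T_\ph)$ be relatively open and closed, and set
$\eta=\one_Z\circ\ph$. For almost every $x$, the function
$y\mapsto\eta(xy)$ is a.e.\ constant on $\cN_v$. Hence, given
$a\in\cN_v$, we have $\eta(xya)=\eta(xy)$ for almost every $(x,y)$.
Fixing $y$ again, we obtain $\eta(\,\cdot\,a)=\eta$ a.e.

The elements $a\in\cN$ with this last property form a subgroup, which
contains every $\cN_v$. This subgroup contains $\{0\}\times\bbR^m$,
because the exposed vectors span $\bbR^m$. It projects onto $\bbC^n$,
because the $E_v$ span $\bbC^n$. Thus it is all of $\cN$, and $\eta$ is
a.e.\ constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2} in case {\rm (B)}]
By Subsection \ref{Cayley-subsec}, it suffices to check the hypothesis of
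Theorem \ref{Siegel-thm} when \eqref{Jordan} holds. We refer to
\cite[Chapters III and IV]{FK} for the facts on Jordan algebras. Write
$e=c_1+\dots+c_q$, where the $c_j$ are orthogonal primitive idempotents.

For $y\in\overline\Omega$ we have $(e-c_j)\cdot y\ge0$. Equality holds
if and only if the Jordan product of $y$ and $e-c_j$ vanishes. Since
$c_j$ is primitive, this means that $y$ is a multiple of $c_j$. Hence
$v_j=c_j/|c_j|$ is exposed, with $\xi=e-c_j$. By \eqref{Jordan},
$E_{v_j}$ is the range of the projection $\pi(c_j)$. These ranges span
$\bbC^n$, because $\sum_j\pi(c_j)=I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-1}]
Let $J=[\essinf\ph,\esssup\ph]$. The operator $T_\ph$ is self-adjoint and
$\langle T_\ph f,f\rangle=\int_X\ph|f|^2$. Hence
$\sigma_e(T_\ph)\subseteq\sigma(T_\ph)\subseteq J$. Both endpoints of $J$
belong to $R(\ph)$. By Theorem \ref{main-2}, they lie in one connected
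subset of $\sigma_e(T_\ph)$, which must then be all of $J$.
\end{proof}

\begin{cor}
Let $X$ be an admissible boundary.
\begin{itemize}
\item[(i)] If $Y\subseteq X$ and $X\setminus Y$ both have positive
measure, then $\sigma(T_{\one_Y})=[0,1]$.
\item[(ii)] For real $\ph$, the operator $T_\ph$ is Fredholm if and only
if there exists $c>0$ such that $\ph\ge c$ a.e.\ or $\ph\le-c$ a.e. In
that case it is invertible.
\end{itemize}
\end{cor}

\section{The essential spectrum on the sphere}\label{sphere-sec}

We now work on $\bbH_n$, $n\ge1$, where $\Phi(z,z)=\frac14|z|^2$. Under
the Cayley transform, the symbol of Theorem \ref{main-3} becomes
$$
\ph_\tau[z,t]=\big(|z|^2/2\big)^{i\tau}\,.
$$
For $\lambda>0$ and a multi-index $\gamma$, let $e_{\gamma,\lambda}$ be
the function $z^\gamma e^{-\lambda|z|^2/4}$ divided by its norm in
$L^2(\bbC^n)$. These functions form an orthonormal basis of
$\cF_{\lambda\Phi}$. By the Paley--Wiener theorem, the expansion
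\begin{equation}\label{expansion}
\widehat f(\cdot,\lambda)=\sum_\gamma f_\gamma(\lambda)\,e_{\gamma,\lambda}
\end{equation}
defines a unitary map $f\mapsto(f_\gamma)_\gamma$ from $H^2(\bbH_n)$ onto
$\bigoplus_\gamma L^2(0,\infty)$.

\begin{lem}\label{diag-lem}
For $f\in H^2(\bbH_n)$ we have
$$
(T_{\ph_\tau}f)_\gamma(\lambda)
=\frac{\Gamma(|\gamma|+n+i\tau)}{\Gamma(|\gamma|+n)}\,
\lambda^{-i\tau}f_\gamma(\lambda)\,.
$$
\end{lem}

\begin{proof}
The symbol does not depend on $t$. By \eqref{P-fibre}, $T_{\ph_\tau}$
acts on the fibre $\cF_{\lambda\Phi}$ as $\Pi_{\lambda\Phi}\,\ph_\tau$.
Since $\ph_\tau$ is radial, this operator is diagonal in the basis
$\{e_{\gamma,\lambda}\}$. In polar coordinates, with $s=|z|^2/2$, its
diagonal entries are
$$
\frac{\int_0^\infty s^{|\gamma|+n-1+i\tau}e^{-\lambda s}\,ds}
{\int_0^\infty s^{|\gamma|+n-1}e^{-\lambda s}\,ds}
=\frac{\Gamma(|\gamma|+n+i\tau)}{\Gamma(|\gamma|+n)}\,\lambda^{-i\tau}\,,
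$$
as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-3}]
Multiplication by $\lambda^{-i\tau}$ on $L^2(0,\infty)$ is unitary, and
its spectrum is $\bbT$. By Lemma \ref{diag-lem}, $T_{\ph_\tau}$ is a
normal operator whose spectrum is the closure of $\bigcup_kr_k\bbT$. The
functional equation of $\Gamma$ gives
\begin{equation}\label{ratio}
\frac{r_{k+1}}{r_k}=\Big(1+\frac{\tau^2}{(k+n)^2}\Big)^{1/2}>1\,,
\end{equation}
and $r_k\to1$ by Stirling's formula. Hence the spectrum is the set in the
statement. It has no isolated points and the operator is normal, so it
coincides with the essential spectrum.
\end{proof}

In this example $R(\ph_\tau)=\bbT$ is the outermost component of the
essential spectrum, in agreement with Theorem \ref{main-2}.

\section{The Fredholm index and final remarks}\label{final-sec}

The gap between the first two circles in Theorem \ref{main-3} separates
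the lowest Fock level from all the others. We use it to produce
operators of non-zero index.

\begin{thm}\label{index-thm}
Let $n\ge1$. For every integer $\ell$ there exists a scalar symbol
$\psi\in L^\infty(S)$ such that $T_\psi$ is Fredholm on $H^2(S)$ and
$\ind T_\psi=\ell$.
\end{thm}

\begin{proof}
The constant $1$ gives index $0$, and $T_\psi^*=T_{\bar\psi}$. Hence it
suffices to obtain the index $-\ell$ for each $\ell\ge1$.

Let $H_0\subseteq H^2(S)$ be the subspace of functions invariant under
the rotations $\omega'\mapsto e^{i\theta}\omega'$. It is the closed span
of the powers $\omega_{n+1}^j$, and it corresponds to the summand
$\gamma=0$ in \eqref{expansion}. We set
$$
\psi=\omega_{n+1}^\ell+\frac2{r_1}\,\ph_\tau\,.
$$
Both terms are invariant under the rotations. Hence $H_0$ reduces both of
the corresponding Toeplitz operators.

On $H_0^\perp$, the operator $\frac2{r_1}T_{\ph_\tau}$ has an inverse of
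norm $\frac12$, by Lemma \ref{diag-lem} and \eqref{ratio}. Since
$\|T_{\omega_{n+1}^\ell}\|\le1$, the operator $T_\psi$ is invertible on
$H_0^\perp$.

On $H_0$, multiplication by $\omega_{n+1}$ is a unilateral weighted shift
with weights $\big(\frac{j+1}{j+n+1}\big)^{1/2}$, $j\ge0$. Its $\ell$-th
power is Fredholm of index $-\ell$, and it does not depend on $\tau$. The
norm of $\frac2{r_1}T_{\ph_\tau}$ on $H_0$ is
$$
\frac{2r_0}{r_1}=\frac{2n}{\sqrt{n^2+\tau^2}}\,.
$$
For large $\tau$ this perturbation preserves the Fredholm property and
the index. Hence $T_\psi$ is Fredholm and $\ind T_\psi=-\ell$.
\end{proof}

Some questions are left open. The hypothesis of Theorem
\ref{Siegel-thm} holds for all tube domains and all symmetric Siegel
domains. It fails, for instance, when $m\ge2$, $n\ge1$ and
$\Phi(z,z)\in\Omega$ for all $z\ne0$. We do not know whether
\eqref{HW-eq} holds in that case, or on the boundary of an arbitrary
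smooth bounded pseudoconvex domain. It would also be interesting to know
which compact sets can occur as the part of $\sigma_e(T_\ph)$ that lies
outside the component containing $R(\ph)$.

\begin{thebibliography}{AMPS19}

\bibitem[AMPS19]{AMPS}
N.~Arcozzi, A.~Monguzzi, M.~M. Peloso, and M.~Salvatori,
\emph{Paley--Wiener theorems on the Siegel upper half-space},
J. Fourier Anal. Appl. \textbf{25} (2019), 1958--1986.

\bibitem[BdM79]{BdM}
L.~Boutet~de Monvel, \emph{On the index of Toeplitz operators of several
complex variables}, Invent. Math. \textbf{50} (1979), 249--272.

\bibitem[BS76]{BS}
L.~Boutet~de Monvel and J.~Sj\"ostrand, \emph{Sur la singularit\'e des
noyaux de Bergman et de Szeg\H o}, Ast\'erisque \textbf{34--35} (1976),
123--164.

\bibitem[Cob73]{Cob}
L.~A. Coburn, \emph{Singular integral operators and Toeplitz operators on
odd spheres}, Indiana Univ. Math. J. \textbf{23} (1973), 433--439.

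\bibitem[DJ77]{DJ}
A.~M. Davie and N.~P. Jewell, \emph{Toeplitz operators in several complex
variables}, J. Funct. Anal. \textbf{26} (1977), 356--368.

\bibitem[Dou72]{Dou}
R.~G. Douglas, \emph{Banach algebra techniques in operator theory},
Academic Press, New York, 1972.

\bibitem[DH71]{DH}
R.~G. Douglas and R.~Howe, \emph{On the $C^*$-algebra of Toeplitz
operators on the quarter-plane}, Trans. Amer. Math. Soc. \textbf{158}
(1971), 203--217.

\bibitem[FK94]{FK}
J.~Faraut and A.~Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford
University Press, New York, 1994.

\bibitem[GV01]{GV}
S.~Grudsky and N.~Vasilevski, \emph{Bergman--Toeplitz operators: radial
component influence}, Integral Equations Operator Theory \textbf{40}
(2001), 16--33.

\bibitem[HW54]{HW}
P.~Hartman and A.~Wintner, \emph{The spectra of Toeplitz's matrices},
Amer. J. Math. \textbf{76} (1954), 867--882.

\bibitem[Kor65]{Kor}
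A.~Kor\'anyi, \emph{The Poisson integral for generalized half-planes and
bounded symmetric domains}, Ann. of Math. (2) \textbf{82} (1965),
332--350.

\bibitem[KS72]{KS}
A.~Kor\'anyi and E.~M. Stein, \emph{$H^2$ spaces of generalized
half-planes}, Studia Math. \textbf{44} (1972), 379--388.

\bibitem[LT21]{LT}
M.~Ludewig and G.~C. Thiang, \emph{Gaplessness of Landau Hamiltonians on
hyperbolic half-planes via coarse geometry}, Comm. Math. Phys.
\textbf{386} (2021), 87--106.

\bibitem[OV79]{OV}
R.~D. Ogden and S.~V\'agi, \emph{Harmonic analysis of a nilpotent group
and function theory on Siegel domains of type II}, Adv. in Math.
\textbf{33} (1979), 31--92.

\bibitem[Pas81]{Pas}
W.~L. Paschke, \emph{$K$-theory for commutants in the Calkin algebra},
Pacific J. Math. \textbf{95} (1981), 427--434.

\bibitem[PS77]{PS}
D.~H. Phong and E.~M. Stein, \emph{Estimates for the Bergman and
Szeg\H o projections on strongly pseudo-convex domains}, Duke Math. J.
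\textbf{44} (1977), 695--704.

\bibitem[QV07]{QV}
R.~Quiroga-Barranco and N.~Vasilevski, \emph{Commutative $C^*$-algebras
of Toeplitz operators on the unit ball, I}, Integral Equations Operator
Theory \textbf{59} (2007), 379--419.

\bibitem[Roc70]{Roc}
R.~T. Rockafellar, \emph{Convex analysis}, Princeton University Press,
Princeton, NJ, 1970.

\bibitem[Sat80]{Sat}
I.~Satake, \emph{Algebraic structures of symmetric domains}, Iwanami
Shoten and Princeton University Press, 1980.

\bibitem[Ste93]{Ste}
E.~M. Stein, \emph{Harmonic analysis: real-variable methods,
orthogonality, and oscillatory integrals}, Princeton University Press,
Princeton, NJ, 1993.

\bibitem[SZ10]{SZ}
C.~Sundberg and D.~Zheng, \emph{The spectrum and essential spectrum of
Toeplitz operators with harmonic symbols}, Indiana Univ. Math. J.
\textbf{59} (2010), 385--394.

\bibitem[Ven72]{Ven}
U.~Venugopalkrishna, \emph{Fredholm operators associated with strongly
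pseudoconvex domains in $\bbC^n$}, J. Funct. Anal. \textbf{9} (1972),
349--373.

\bibitem[Wid64]{Wid}
H.~Widom, \emph{On the spectrum of a Toeplitz operator}, Pacific J. Math.
\textbf{14} (1964), 365--375.

\end{thebibliography}

\end{document}
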